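\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rd}[1]{\lfloor #1\rceil}
\newcommand{\fr}[1]{\langle #1\rangle}

\title{Rankin-type bounds for van der Waerden numbers\\ hold for any number of colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $w(k;r)>2^{(k\log_2 r)^{(\log k)/20}}$ for all large $k$ and all $r\ge 2$. This follows from a single estimate in which $k\log r$ takes over the role that $\log r$ has in the bounds of Behrend and Rankin. Our colorings are defined on the real line, and the method applies to polynomial images of any given $k$-point pattern of diameter at most $\exp(k^{1-\varepsilon})$. As a consequence, Euclidean space of any dimension has a two-coloring with no monochromatic $k$-term arithmetic progression whose step has length between $1$ and $2^{k^{(\log k)/20}}$.
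\end{abstract}

\section{Introduction}\label{sec:intro}

The {\it van der Waerden number} $w(k;r)$ is the least $N$ for which, however $[N]:=\{1,\ldots,N\}$ is colored with $r$ colors, some color class contains a $k$-term arithmetic progression ($k$-AP). Van der Waerden \cite{vdW} showed that it is finite. Shelah \cite{Shelah} gave a primitive recursive upper bound, and Gowers \cite{Gowers} gave one which is a tower of bounded height. For fixed $k$, upper bounds that are quasipolynomial in $r$ are due to Kelley and Meka \cite{KM} when $k=3$, and appear in a recent preprint of OpenAI \cite{OAIupper} for general $k$.

Lower bounds have been studied in two regimes. In the first, $r$ is fixed and $k$ grows. Exponential bounds go back to Erd\H{o}s and Rado \cite{ER}, Berlekamp \cite{Berlekamp}, and Erd\H{o}s and Lov\'asz \cite{EL}, with later improvements in \cite{Szabo,KS,Hunter,CFS}. Erd\H{o}s \cite{Erdos} asked whether $w(k;2)$ grows super-exponentially. Fox and Hunter \cite{FH} settled the three-color version by proving that $w(k;3)>2^{k(\log^*k)/4}$ for large $k$. They also showed that $w(k;r)\ge r^{(1-\varepsilon)k\log k}$ once $k$ is large and $r\ge(\log k)^{3/\varepsilon}$. A subsequent preprint of OpenAI \cite{OAI} answers Erd\H{o}s's question, giving $w(k;r)>k^{ck\lfloor\log_2r\rfloor}$ with $c=10^{-5}$ for all large $k$ and all $r\ge2$. For fixed $r$, the logarithm of each of these bounds is $k^{1+o(1)}$.

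In the second regime, $k$ is fixed and $r$ grows. Here the constructions of Behrend \cite{Behrend} and Rankin \cite{Rankin} give
\begin{equation}\label{eq:rankin}
\log w(k;r)\ge c_k(\log r)^{\lceil\log_2k\rceil}.
\end{equation}
We show that a bound of this shape already holds for two colors, with $k\log r$ as the base of the power.

\begin{thm}\label{thm:main}
If $k$ is sufficiently large, then for every $r\ge2$,
$$w(k;r)>2^{(k\log_2r)^{(\log k)/20}}.$$
In particular, $w(k;3)\ge w(k;2)>2^{k^{(\log k)/20}}$.
\end{thm}

The proof gives every number a label and colors the labels at random. This succeeds if each $k$-AP sees many different labels, while only few sequences of labels occur along $k$-APs. The same outline is used in \cite{OAI}, where a label records a box in a torus and one squared norm; see also Green \cite{Green}. Rankin's construction suggests iterating, by repeatedly splitting a number into digits and summing their squares. The obstacle is that carries from different rounds get multiplied together, so the natural bound on the number of label sequences soon becomes useless.

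We use two ingredients to get past this. The first is Lemma~\ref{lem:amplify}. It replaces a round of Rankin's construction by the map $x\mapsto\theta x^2$ on polynomials whose coefficients are taken modulo one, so that all the carries of a round form a single element of a ring. The second is Lemma~\ref{lem:encode}. It simulates this map using only rounding, linear operations, and multiplication by the original input, so that carries are never multiplied by one another. Each round then costs only a constant factor in the logarithm of the number of label sequences, and we can afford on the order of $\log k$ rounds.

Leaving the number $s$ of rounds free gives the following more precise result.

\begin{thm}\label{thm:uniform}
There is an absolute constant $c>0$ such that for all integers $r\ge2$, $s\ge1$ and $k\ge2^s$,
$$\log_2w(k;r)>\left(\frac{c\,k\log r}{145^s\log(k\log r)}\right)^s.$$
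\end{thm}

\noindent For $s=1$ this is the classical bound $\log w(k;r)=\Omega(k\log r)$, up to a logarithmic factor. For fixed $k$ and $s=\lfloor\log_2k\rfloor$ it gives $(\log r)^{\lfloor\log_2k\rfloor-o(1)}$, whose exponent is asymptotically within one of that in \eqref{eq:rankin}. Theorem~\ref{thm:main} comes from an intermediate value of $s$.

\subsection{Progressions in Euclidean space}

Erd\H{o}s, Graham, Montgomery, Rothschild, Spencer, and Straus \cite{EGMRSS} two-colored $\R^n$ according to the distance from the origin so that no $6$-AP with step of length one is monochromatic. Conlon and Wu \cite{CW} used random colorings of this kind for an off-diagonal problem. One may ask how wide a range of step lengths can be avoided by one coloring, in all dimensions. Restricting to a line shows that this is at least as hard as bounding $w(k;2)$ from below. We obtain the same bound for this harder problem.

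\begin{thm}\label{thm:euclid}
If $k$ is sufficiently large, then for every $n$ there is a two-coloring of $\R^n$ with no monochromatic $k$-AP whose step has length between $1$ and $2^{k^{(\log k)/20}}$.
\end{thm}

\subsection{Other patterns}

Our argument does not use that the terms of a progression are equally spaced. It applies to very sparse patterns, and to their images under polynomials of large degree. Progressions are the case $S=[k]$ and $g=1$ of the next theorem.

\begin{thm}\label{thm:patterns}
Let $0<\varepsilon<1$ and let $k$ be sufficiently large in terms of $\varepsilon$. Suppose that $S\subseteq[M]$ has $k$ elements and that $g^4\log M\le k^{1-\varepsilon}$. Then $\R$ has a two-coloring in which $P(S)$ is not monochromatic for any nonconstant real polynomial $P$ of degree at most $g$ whose leading coefficient has absolute value between $1$ and $2^{k^{\varepsilon^2(\log k)/20}}$.
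\end{thm}

\noindent{\bf Organization.} Section~\ref{sec:squares} contains our substitute for a round of Rankin's construction. In Section~\ref{sec:programs} we introduce rounding programs and use them to iterate it. In Section~\ref{sec:labels} we define the labels and establish their two properties. Section~\ref{sec:vdw} proves a general theorem and deduces Theorems~\ref{thm:main}--\ref{thm:patterns} from it.

Logarithms without a subscript are natural, and all implied constants are absolute.

\section{Squares of polynomials modulo one}\label{sec:squares}

For a real number $u$, put $\rd{u}=\lfloor u+1/2\rfloor$ and $\fr{u}=u-\rd{u}\in[-1/2,1/2)$. We apply these operations, and the floor function, to polynomials one coefficient at a time. For $u\in\R[X]$, let $|u|_1$ be the sum and $|u|_\infty$ the maximum of the absolute values of the coefficients. Then $|uv|_1\le|u|_1|v|_1$ and $|uv|_\infty\le|u|_1|v|_\infty$. The quantity $\|u\|:=|\fr{u}|_\infty$ is the distance from $u$ to $\Z[X]$, and it satisfies the triangle inequality. We write $u\equiv v$ if $u-v\in\Z[X]$.

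The lemma below turns a polynomial $x$ of size about $b^{-J/2}$ or more into one of size about $1/b$ or more. The coefficients of $\theta$ are moments of a positive measure. This makes the relevant coefficients of $\theta x^2$ close to positive definite Hankel forms in $x$, which grow at a controlled rate.

\begin{lem}\label{lem:amplify}
Let $n,J\ge1$ and $b\ge2$ be integers. There is a nonzero $\theta\in\Z[X]$ with $\deg\theta\le2n+J$ and $|\theta|_1\le(4b)^{2n+J}$ such that the following holds. If $x\in\R[X]$ has degree at most $n$ and
$$2^{10n}b^{-J}\le|x|_1^2\le\frac1{16b},$$
then $\|\theta x^2\|\ge1/(16b)$.
\end{lem}

\begin{proof}
Let $\tau$ be uniformly distributed on the points $\tau_i=b(1+i/n)$ with $0\le i\le n$, so that $b\le\tau\le2b$. Put $G=2n+J$ and
$$\theta=\sum_{i=0}^G\rd{\mathbb{E}\tau^i}X^{G-i}.$$
This polynomial is monic, and $|\theta|_1\le\sum_{i=0}^G(2b)^i\le(4b)^G$.

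Fix $x$ as in the statement. Lagrange interpolation at $\tau_0,\ldots,\tau_n$ gives
$$|x|_1\le\max_i|x(\tau_i)|\sum_{i=0}^n\frac{(3b)^n}{(b/n)^n\,i!\,(n-i)!}=\frac{(6n)^n}{n!}\max_i|x(\tau_i)|\le18^n\max_i|x(\tau_i)|.$$
Hence $\mathbb{E}\,x(\tau)^2\ge18^{-2n}|x|_1^2/(n+1)\ge2^{-10n}|x|_1^2\ge b^{-J}$.

For $j\in\Z$ let $h_j=\mathbb{E}[\tau^jx(\tau)^2]$. We have $h_J\ge1$ and $h_j\le2bh_{j-1}$, and $h_j\to0$ as $j\to-\infty$. So the least $j$ with $h_j\ge1/(8b)$ exists, and it satisfies $j\le J$ and $h_j<1/4$. Write $x^2=\sum_{u=0}^{2n}f_uX^u$. Then $h_j=\sum_uf_u\mathbb{E}\tau^{j+u}$. As $j+2n\le G$, the coefficient of $X^{G-j}$ in $\theta x^2$ is
$$\sum_{u:\,j+u\ge0}f_u\rd{\mathbb{E}\tau^{j+u}}.$$
Negative moments of $\tau$ lie in $(0,1)$, so this coefficient differs from $h_j$ by at most $|x^2|_1\le1/(16b)$. It therefore lies in $[1/(16b),1/2]$.
\end{proof}

\section{Rounding programs}\label{sec:programs}

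A {\it program} of {\it length} $m$ consists of integers
$$0=e_0<e_1\le\cdots\le e_m,\qquad 0=\nu_0\le\nu_1\le\cdots\le\nu_m,$$
and polynomials $\alpha_{ij}\in\R[X]$ with $\deg\alpha_{ij}\le\nu_i-\nu_j$ for $0\le j<i\le m$. To run it with {\it input} $d\in\R$ and {\it seed} $y\in\Z[X]$, set $z_0=y$, and in step $i=1,\ldots,m$ compute
\begin{equation}\label{eq:program}
u_i=\sum_{j<i}\alpha_{ij}\,d^{\,e_i-e_j}z_j,\qquad z_i=\rd{u_i}.
\end{equation}
The {\it output} is $u_m$. We call $e_i$ the {\it degree} and $\nu_i$ the {\it width} of step $i$. The degree and width of the program are $e_m$ and $\nu_m$. When the seed is $1$ we write $u_i(d)$ and $z_i(d)$, and we say that the program {\it $\delta$-detects} $d$ if $\|u_i(d)\|\ge\delta$ for some $i$.

The coefficients of $u_i(d)$ are generalized polynomials in $d$ in the sense of Bergelson and Leibman \cite{BL}. Nested expressions like \eqref{eq:program} appear in the work of Huang, Shao, and Ye \cite{HSY} on nil-Bohr sets. Our aim in this section is to find a few small programs which between them detect a very long range of inputs.

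\subsection{Squaring by linear operations}

The starting point is a standard identity from the theory of generalized polynomials. If $\xi=z+x$ with $x\in\R[X]$ and $z\in\Z[X]$, then for all $y,w\in\Z[X]$,
\begin{equation}\label{eq:identity}
\xi\bigl(\xi y-2(zy+w)\bigr)=(x+z)\bigl((x-z)y-2w\bigr)\equiv x(xy-2w).
\end{equation}

Let $R\ge1$. We say that a map $F:\Z[X]\to\R[X]$ {\it $R$-encodes} $x\in\R[X]$ if, for every $y\in\Z[X]$ with $|y|_\infty\le R$, there is $w\in\Z[X]$ with
$$|w-xy|_\infty\le3/4\qquad\text{and}\qquad\|F(y)-x(xy-2w)\|\le1/R.$$
This property is preserved when $R$ is decreased. Such a map can be used in two ways. If $|y|_\infty\le R$ and $|xy|_\infty<1/4$, then $w=0$, and so
\begin{equation}\label{eq:fine}
\|F(y)-x^2y\|\le1/R.
\end{equation}
On the other hand, $x(xy-2w)+x^2y=2x(xy-w)$. So for every $y$ with $|y|_\infty\le R$ we have
\begin{equation}\label{eq:coarse}
\|F(y)+x^2y\|\le\tfrac32|x|_1+1/R.
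\end{equation}
Thus, modulo one, $F$ multiplies small seeds by $x^2$ very accurately, and large seeds by $-x^2$ less accurately. One use of each kind performs a round of the iteration. For $\theta\in\Z[X]$, define
$$F^\theta(y)=F\bigl(\rd{\theta(2\rd{\theta v}-\theta v)}\bigr),\qquad\text{where }v=\fr{F(y)}.$$

\begin{lem}\label{lem:encode}
Let $\theta\in\Z[X]$ be nonzero, and let $R'\ge1$ and $R\ge8|\theta|_1^2R'$. Suppose that $F$ $R$-encodes $x$, where $|x|_1\le1/(8R')$. Then $F^\theta$ $R'$-encodes $x':=\fr{\theta x^2}$. Moreover, $\|\theta\fr{F(1)}-x'\|\le1/R'$.
\end{lem}

\begin{proof}
Write $\xi=\theta x^2=z+x'$ with $z\in\Z[X]$, and let $y\in\Z[X]$ satisfy $|y|_\infty\le R'$. We have $|xy|_\infty\le1/8$, $|x^2y|_\infty\le1/64$ and $R\ge8$. So \eqref{eq:fine} gives
$$v:=\fr{F(y)}=x^2y+\eta\qquad\text{with }|\eta|_\infty\le1/R.$$
Thus $|\theta v-\xi y|_\infty\le|\theta|_1/R\le1/(8R')$. The case $y=1$ is the last assertion of the lemma.

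Put $w=\rd{\theta v}-zy$. Then $|w-x'y|_\infty=|\rd{\theta v}-\xi y|_\infty\le1/2+1/8\le3/4$. Next let $y'=\rd{\theta(2\rd{\theta v}-\theta v)}$, so that $F^\theta(y)=F(y')$. Substituting $\rd{\theta v}=zy+w$ and $\theta v=\xi y+\theta\eta$, we get
$$y'=-\theta\bigl(\xi y-2(zy+w)\bigr)+\eta'\qquad\text{with }|\eta'|_\infty\le1/2+|\theta|_1^2/R\le1.$$
Multiplying by $-x^2$ and applying \eqref{eq:identity} shows that
$$-x^2y'\equiv x'(x'y-2w)-x^2\eta'.$$
Since $|v|_\infty\le1/2$, we have $|2\rd{\theta v}-\theta v|_\infty\le|\theta|_1/2+1$, and therefore $|y'|_\infty\le2|\theta|_1^2\le R$. We may thus apply \eqref{eq:coarse} to $y'$, which yields
$$\|F^\theta(y)-x'(x'y-2w)\|\le\tfrac32|x|_1+\frac1R+|x|_1^2\le\left(\frac3{16}+\frac18+\frac1{64}\right)\frac1{R'}\le\frac1{R'}.$$
This is what was required.
\end{proof}

We say that a program {\it computes} $F$ on input $d$ if $F$ is the map from seeds to outputs.

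\begin{lem}\label{lem:compose}
Let $\Pi$ be a program of length $m$, degree $e$ and width $\nu$, and let $\theta\in\Z[X]$ be nonzero. There is a program $\Pi^\theta$ of length $2m+2$, degree $2e$ and width $2\nu+2\deg\theta$ such that, whenever $\Pi$ computes $F$ on input $d$, the program $\Pi^\theta$ computes $F^\theta$ on input $d$. Step $m+1$ of $\Pi^\theta$ has degree $e$, and $u_{m+1}(d)=\theta\fr{F(1)}$.
\end{lem}

\begin{proof}
First run $\Pi$. Then $v=u_m-z_m=\sum_{j<m}\alpha_{mj}d^{\,e-e_j}z_j-z_m$. So
$$u_{m+1}=\theta v\qquad\text{and}\qquad u_{m+2}=2\theta z_{m+1}-\theta^2v$$
are steps of the form \eqref{eq:program}. Both have degree $e$, and their widths are $\nu+\deg\theta$ and $\nu+2\deg\theta$. Now append a second copy of $\Pi$ in which $z_{m+2}$ plays the part of $z_0$, with all degrees increased by $e$ and all widths increased by $\nu+2\deg\theta$.
\end{proof}

\subsection{Detecting a long range of inputs}

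Lemma~\ref{lem:encode} requires $x$ to be small. If it is not, then $x$ is already large enough for the next round, and we skip the present one. We do not know in advance which rounds will be skipped, so we use one program for each possibility.

\begin{lem}\label{lem:detect}
Let $s,q,\mu$ be positive integers, and put $A=32s$ and $n=272s^24^sq$. Suppose that $q\ge A$ and $\mu\ge2A^2+\log_2n$. Then there are programs $\Pi_I$, indexed by the subsets $I\subseteq[s-1]$, with the following properties.
\begin{enumerate}
\item $\Pi_I$ has degree at most $2^{|I|}$, length at most $4\cdot2^{|I|}$ and width at most $2n$.
\item Every real $d$ with $1\le|d|\le2^{\mu(2^{s-1}q)^s}$ is $2^{-4A\mu}$-detected by some $\Pi_I$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $D=34Aq$. For $0\le i\le s-1$, put $n_i=(i+1)4^iD$ and $J_i=4^{i+1}D$. Thus $n_{i+1}=4n_i+J_i$ and $n_{s-1}=n$. Define $a_{s-1}=\mu$ and
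$$a_i=4^{i+1}q\,a_{i+1}=\frac{J_ia_{i+1}}{34A}\qquad(0\le i\le s-2).$$
Then $qa_0=\mu(2^{s-1}q)^s$. For $0\le i\le s-2$, using $a_{i+1}\ge2A^2$ and $q\ge A$, we have
\begin{equation}\label{eq:params}
a_i\ge sJ_i\ge2n_i+J_i\qquad\text{and}\qquad a_i\ge2Aa_{i+1}.
\end{equation}

A {\it state of level $i$} is a pair $(\Pi,\ell)$, where $\Pi$ is a program of width at most $2n_i$ and $\ell\in\{a_i,2Aa_i\}$. Call it {\it good for $d$} if there is $x\in\R[X]$ such that
\begin{itemize}
\item[(a)] $\deg x\le n_i$, $x=\fr{x}$ and $|x|_1\ge2^{-\ell}$;
\item[(b)] the map computed by $\Pi$ on input $d$ $2^{A\ell}$-encodes $x$;
\item[(c)] $\|u_j(d)-x\|\le2^{-A\ell}$ for some step $j$ whose degree is at most half that of $\Pi$.
\end{itemize}
We build a binary tree of states, not depending on $d$, in which every $d$ in the given range has a good state at every level.

\medskip
{\bf Step 1: The root.} Let $\beta=2^{a_0-1}$ and $\alpha=\sum_{j=1}^D\beta^{-j}X^j$. The root is $(\Pi,a_0)$, where $\Pi$ has the two steps
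$$u_1=\alpha dz_0,\qquad u_2=\alpha^2d^2z_0-2\alpha dz_1,$$
of degrees $1,2$ and widths $D,2D$. We claim that it is good for $d$, with $x=\fr{\alpha d}$.

Condition (c) holds for the first step. With $\xi=\alpha d$, the output on seed $y$ is $\xi(\xi y-2\rd{\xi y})$. So (b) follows from \eqref{eq:identity} with $w=\rd{\xi y}-\rd{\xi}y$, which satisfies $|w-xy|_\infty\le1/2$. For (a), note that $1\le|d|\le2^{qa_0}\le\beta^D/2$. The least $j\ge1$ with $|d|\beta^{-j}\le1/2$ is therefore at most $D$, and it has $|d|\beta^{-j}\ge1/(2\beta)=2^{-a_0}$.

\medskip
{\bf Step 2: The children of a state.} Let $(\Pi,\ell)$ have level $i\le s-2$. Let $b=2^{\lceil12\ell/J_i\rceil}$, and let $\theta$ be given by Lemma~\ref{lem:amplify} with parameters $n_i,J_i,b$. The two children are
$$(\Pi,2Aa_{i+1})\qquad\text{and}\qquad(\Pi^\theta,a_{i+1}).$$
They are states of level $i+1$, since $\Pi^\theta$ has width at most $4n_i+2(2n_i+J_i)=2n_{i+1}$.

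Suppose that $x$ shows $(\Pi,\ell)$ to be good for $d$. If $|x|_1\ge2^{-2Aa_{i+1}}$, then the same $x$ shows that the first child is good, because $2Aa_{i+1}\le\ell$. So assume that $|x|_1<2^{-2Aa_{i+1}}$. By \eqref{eq:params} we have $\ell\ge J_i$, and hence
$$\log_2(16b)\le\frac{17\ell}{J_i}\le\frac{34Aa_i}{J_i}=a_{i+1},\qquad\log_2|\theta|_1\le sJ_i\cdot\frac{15\ell}{J_i}=15s\ell.$$
As also $\ell\ge n_i$, we obtain
$$2^{10n_i}b^{-J_i}\le2^{-2\ell}\le|x|_1^2\le2^{-a_{i+1}}\le\frac1{16b}.$$
Lemma~\ref{lem:amplify} now shows that $x'=\fr{\theta x^2}$ has $|x'|_1\ge1/(16b)\ge2^{-a_{i+1}}$. Its degree is at most $n_{i+1}$, so it satisfies (a) for the second child.

Put $R=2^{A\ell}$ and $R'=2^{Aa_{i+1}}$. Then $8R'\le(R')^2\le2^\ell$. It follows that $|x|_1\le1/(8R')$ and $8|\theta|_1^2R'\le2^{30s\ell+\ell}\le R$. Conditions (b) and (c) for $x'$ follow from Lemmas~\ref{lem:encode} and~\ref{lem:compose}. So the second child is good for $d$.

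\medskip
{\bf Step 3: The leaves.} Index each state of level $s-1$ by the set $I\subseteq[s-1]$ of levels at which its path from the root enters a second child. By Lemma~\ref{lem:compose}, its program has degree $2^{|I|+1}$ and length $2^{|I|+2}-2$. Let $\Pi_I$ be the initial part of this program formed by the steps of degree at most $2^{|I|}$. Then property 1 holds.

Given $d$ in the stated range, some leaf is good for $d$, with $\mu\le\ell\le2A\mu$. As $2^\ell\ge4n$, condition (a) gives $\|x\|\ge2^{-\ell}/(n+1)\ge2^{1-2\ell}$. By (c), some step $j$ of the corresponding $\Pi_I$ satisfies
$$\|u_j(d)\|\ge2^{1-2\ell}-2^{-A\ell}\ge2^{-2\ell}\ge2^{-4A\mu}.$$
This proves property 2.
\end{proof}

\section{Labels along polynomial progressions}\label{sec:labels}

Fix a program of length $m$ and an even positive integer $L$. The {\it $L$-label} of a real number $d$ is
$$\phi(d)=\bigl(\lfloor L\fr{u_1(d)}\rfloor,\ldots,\lfloor L\fr{u_m(d)}\rfloor\bigr).$$
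It records each rounding error to precision $1/L$, and it takes finitely many values.

\subsection{There are few sequences of labels}

We count by means of hyperplane arrangements, as is done in \cite{CW,OAI}. Bounds on the number of subwords of a generalized polynomial sequence were proved by Adamczewski and Konieczny \cite{AK}. For us it is essential that the exponent below is linear in the width, polynomial in the length and degree, and independent of the $\alpha_{ij}$.

We use the classical fact that $h$ hyperplanes cut $\R^Q$ into at most $\sum_{j\le Q}\binom hj\le(h+1)^Q$ regions. It implies that $h$ inequalities of the form $f\ge a$, with $f$ linear, have at most $(h+1)^Q$ joint truth patterns on $\R^Q$. Indeed, choose a point for each pattern and lower each $a$ slightly. The chosen points then lie in distinct regions.

\begin{lem}\label{lem:count}
Let $e,g,n,M$ be positive integers with $M\ge\max(2,eg)$, and let $S\subseteq[M]$. Let $\phi$ be the $L$-label of a program of degree at most $e$, length $m\le4e$ and width at most $n$. As $P$ ranges over the real polynomials of degree at most $g$, the number of sequences $(\phi(P(t)))_{t\in S}$ is at most
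$$\exp\Bigl(O\bigl(e^3gn\,(eg\log(nM)+\log L)\bigr)\Bigr).$$
\end{lem}

\begin{proof}
{\bf Step 1: Isolating the carries.} For $j\le i$, let $\mathcal P_{ij}$ be the space of polynomials in $\R[t,X]$ of degree at most $g(e_i-e_j)$ in $t$ and at most $\nu_i-\nu_j$ in $X$. Fix $P$. We construct sequences $\gamma_i:S\to\Z[X]$, and polynomials $p_{ij}\in\mathcal P_{ij}$ with integer coefficients and $p_{ii}=1$, such that $\deg\gamma_i(t)\le\nu_i$ and
\begin{equation}\label{eq:carries}
z_i(P(t))=\sum_{j\le i}p_{ij}(t)\gamma_j(t)\qquad(t\in S).
\end{equation}
Take $\gamma_0=1$. If this has been done for all indices less than $i$, then \eqref{eq:program} gives
$$u_i(P(t))=\sum_{j<i}f_{ij}(t)\gamma_j(t),\qquad\text{where }f_{ij}=\sum_{j\le l<i}\alpha_{il}P^{e_i-e_l}p_{lj}\in\mathcal P_{ij}.$$
For $j<i$, let $p_{ij}=\rd{f_{ij}}$ and $\rho_{ij}=\fr{f_{ij}}$, where we round the coefficients of $f_{ij}$ as a polynomial in two variables. Define
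\begin{equation}\label{eq:vi}
v_i(t)=\sum_{j<i}\rho_{ij}(t)\gamma_j(t),\qquad\gamma_i(t)=\rd{v_i(t)}.
\end{equation}
The difference $u_i(P(t))-v_i(t)=\sum_{j<i}p_{ij}(t)\gamma_j(t)$ lies in $\Z[X]$. So \eqref{eq:carries} holds for $i$, and $\fr{u_i(P(t))}=\fr{v_i(t)}$.

Let $Q=m(eg+1)(n+1)$. For each $i$, the polynomials $\rho_{ij}$ have at most $Q$ coefficients in total, each of absolute value at most $1/2$. Also $|\rd{u}|\le2|u|$ for real $u$. Induction on $i$ therefore gives
$$|v_i(t)|_\infty\le\tfrac12Q^iM^{ge_i},\qquad|\gamma_i(t)|_\infty\le Q^iM^{ge_i}\le B:=Q^mM^{ge}.$$

\medskip
{\bf Step 2: Counting.} Let $\sigma_i=(\lfloor Lv_i(t)\rfloor)_{t\in S}$. As $L$ is even, $\sigma_i$ determines $\gamma_i$, and hence also
$$\lfloor L\fr{u_i(P(t))}\rfloor=\lfloor Lv_i(t)\rfloor-L\gamma_i(t).$$
So it is enough to count the possibilities for $(\sigma_1,\ldots,\sigma_m)$.

Suppose $\sigma_1,\ldots,\sigma_{i-1}$ are given, so that $\gamma_0,\ldots,\gamma_{i-1}$ are known. By \eqref{eq:vi}, each coefficient of each $v_i(t)$ is then a known linear function of at most $Q$ real parameters, namely the coefficients of the $\rho_{ij}$. There are at most $M(n+1)$ such functions. Comparing them with the numbers $a/L$, for integers $|a|\le LB$, determines $\sigma_i$. With $h=M(n+1)(2LB+1)$, there are thus at most $(h+1)^Q$ possibilities for $\sigma_i$, and at most $(h+1)^{Qm}$ in all.

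Finally, $Qm=O(e^3gn)$ and $\log Q=O(\log(nM))$, so $\log(h+1)=O(eg\log(nM)+\log L)$.
\end{proof}

\subsection{No label is repeated often}

We first bound the denominators of a polynomial that takes integer values at a few points. The determinant argument for the second assertion is of the kind used by Konyagin and Steger \cite{KoSt}.

\begin{lem}\label{lem:denominators}
Let $U$ be a set of $2E$ integers, where $E\ge1$. Let $V=\prod(t'-t)$, the product being over pairs $t<t'$ in $U$, and let $\Delta$ be the largest integer such that $\Delta^E$ divides $V$. Suppose that $Z\in\R[t]$ has degree less than $2E$ and takes integer values on $U$. Then $VZ\in\Z[t]$. If moreover $1\le\deg Z\le E$, then the leading coefficient of $Z$ lies in $\Delta^{-1}\Z$.
\end{lem}

\begin{proof}
The first assertion is Cramer's rule for the Vandermonde matrix. For the second, let $h=\deg Z$, and let the leading coefficient $\zeta$ have denominator $b$ in lowest terms. For $0\le j<2E$, the polynomial $t^{j-h\lfloor j/h\rfloor}Z^{\lfloor j/h\rfloor}$ has degree $j$ and leading coefficient $\zeta^{\lfloor j/h\rfloor}$. The values of these polynomials on $U$ form an integer matrix with determinant $\pm V\zeta^\kappa$, where $\kappa=\sum_{j<2E}\lfloor j/h\rfloor\ge E$. So $b^E$ divides $V$. Comparing the exponents of each prime shows that $b$ divides $\Delta$.
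\end{proof}

The next lemma says that a repeated label produces an undetected input. Note that $\Delta$ depends only on $U$, and not on the program.

\begin{lem}\label{lem:separate}
Let $U\subseteq[M]$ have $2E$ elements, and let $\Delta$ be as in Lemma~\ref{lem:denominators}, so that $1\le\Delta\le M^{2E}$. Let $P$ be a real polynomial of degree $g\ge1$ with leading coefficient $\lambda$, and let $\Pi$ be a program of degree at most $E/g$. Let $0<\delta\le1/2$ and $L>2EM^{2E^2}/\delta$. If the numbers $P(t)$ with $t\in U$ all have the same $L$-label, then $\Pi$ does not $\delta$-detect $\Delta\lambda$.
\end{lem}

\begin{proof}
With $V$ as in Lemma~\ref{lem:denominators}, we have $\Delta^E\le V\le M^{2E^2}$, and so $2EV/L<\delta$. We use the following observation.
\begin{quote}
$(*)$ Let $1\le h<2E$. If a real polynomial has degree at most $h$ and its values on $U$ lie in an interval of length $1/L$, then its coefficient of $t^h$ has absolute value at most $2E/L$.
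\end{quote}
To see this, subtract a constant and apply Lagrange's formula at $h+1$ points of $U$. The denominators in that formula are nonzero integers.

Let $Z_i,W_i\in\R[t,X]$ be the polynomials of degree less than $2E$ in $t$ that agree on $U$ with $z_i(P(t))$ and $\fr{u_i(P(t))}$, respectively. In particular $Z_0=1$. Lemma~\ref{lem:denominators} applies to the coefficient of each power of $X$ in $Z_i$. Since the labels agree, the coefficient of each power of $X$ in $W_i$ varies on $U$ by at most $1/L$.

We show by induction on $i\ge1$ that $Z_i$ and $W_i$ have degree at most $ge_i$ in $t$, and that
\begin{equation}\label{eq:interpolated}
\sum_{j<i}\alpha_{ij}P^{e_i-e_j}Z_j=Z_i+W_i.
\end{equation}
By the induction hypothesis, the left side has degree at most $ge_i\le E$ in $t$. The two sides agree on $U$, so they are equal. Suppose that $Z_i$ had degree $h>ge_i$ in $t$. Then $W_i$ would also have degree $h$, and their coefficients of $t^h$ would be opposite. Some coefficient of a monomial $t^hX^l$ would then have absolute value at least $1/V$ by Lemma~\ref{lem:denominators}, and at most $2E/L$ by $(*)$. This is impossible. So $Z_i$, and hence $W_i$, has degree at most $ge_i$.

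Let $\zeta_i\in\R[X]$ be the coefficient of $t^{ge_i}$ in $Z_i$, and put $y_i=\Delta^{e_i}\zeta_i$. Then $y_0=1$. For $i\ge1$ we have $1\le ge_i\le E$, so $y_i\in\Z[X]$ by Lemma~\ref{lem:denominators}. Take the coefficient of $t^{ge_i}$ in \eqref{eq:interpolated}, bound the contribution of $W_i$ by $(*)$, and multiply by $\Delta^{e_i}\le V$. With $d=\Delta\lambda$, this gives
$$\Bigl|\sum_{j<i}\alpha_{ij}d^{\,e_i-e_j}y_j-y_i\Bigr|_\infty\le\frac{2EV}L<\delta\le\frac12.$$
It follows by induction that $z_i(d)=y_i$ and $\|u_i(d)\|<\delta$ for every $i\ge1$.
\end{proof}

\section{Lower bounds on van der Waerden numbers}\label{sec:vdw}

All the results of the introduction are consequences of the following theorem.

\begin{thm}\label{thm:master}
There is an absolute constant $c>0$ with the following property. Let $r\ge2$, let $k,g,s,M$ be positive integers with $g2^s\le k\le M$, and let $S\subseteq[M]$ have $k$ elements. Suppose that
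$$K:=\frac{c\,k\log r}{g^4\log(M\log r)}\ge145.$$
Then $\R$ has an $r$-coloring in which $P(S)$ is not monochromatic for any nonconstant real polynomial $P$ of degree at most $g$ whose leading coefficient $\lambda$ satisfies $1\le|\lambda|\le2^{(K/145^s)^s}$.
\end{thm}

\begin{proof}
We take $c\le1$, and no implied constant below depends on $c$. Replacing $s$ by $s-1$ multiplies $(K/145^s)^s$ by $145^{2s-1}/K$. So, decreasing $s$ if necessary, we may assume that $K\ge145^{2s-1}\ge290^s/2$. Call the polynomials in the statement {\it admissible}.

\medskip
{\bf Step 1: The labels.} Put
$$A=32s,\qquad E=g2^{s-1},\qquad q=\left\lceil\frac{64sK}{290^s}\right\rceil,\qquad n=272s^24^sq,$$
and then
$$\mu=2A^2+\lceil\log_2(nM^{2E})\rceil,\qquad\delta=2^{-4A\mu},\qquad L=4EM^{2E^2}/\delta.$$
We have $A\le q\le128sK/290^s$, so Lemma~\ref{lem:detect} supplies programs $\Pi_I$ for $I\subseteq[s-1]$. Each has degree at most $E/g$. For $d\in\R$, let $\Phi(d)$ be the list of the $L$-labels of $d$ for all of these programs.

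\medskip
{\bf Step 2: Each admissible $P$ sees many labels.} Suppose that $\Phi(P(t))$ is constant on a set $U\subseteq S$ of size $2E$. By Lemma~\ref{lem:separate}, there is an integer $1\le\Delta\le M^{2E}\le2^\mu$ such that no $\Pi_I$ $\delta$-detects $\Delta\lambda$. The number $\Lambda=(2^{s-1}q)^s$ is at least $2$ and at least $(K/145^s)^s$. Hence
$$1\le|\Delta\lambda|\le2^{\mu+\Lambda}\le2^{\mu\Lambda},$$
which contradicts Lemma~\ref{lem:detect}. So the number $\kappa$ of distinct values of $\Phi$ on $P(S)$ is at least $k/(2E-1)$. As $k\ge2E$, we have $\kappa\ge2$, and therefore
\begin{equation}\label{eq:kappa}
\kappa-1\ge\frac\kappa2\ge\frac k{4E}.
\end{equation}

\medskip
{\bf Step 3: The number of sequences.} Let $\mathcal N$ be the number of sequences $(\Phi(P(t)))_{t\in S}$ with $P$ admissible. Since $s\le E$ and $s^3=O(E^2)$, we have $\log L=O(E^2\log(nM))$. Apply Lemma~\ref{lem:count} to each $\Pi_I$, with $e=2^{|I|}$ and with $2n$ in place of $n$. As $\sum_I8^{|I|}=9^{s-1}$, we obtain
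$$\log\mathcal N=O\bigl(9^sgnE^2\log(nM)\bigr)=O\bigl(36^sg^3n\log(nM)\bigr).$$
Now $n=O(s^34^sK/290^s)$ and $s^3(288/290)^s=O(1)$, so $36^sn=O(K/2^s)$. In particular $n=O(k\log r)$, and so $\log(nM)=O(\log(M\log r))$. Thus
$$\log\mathcal N=O\left(\frac{g^3K\log(M\log r)}{2^s}\right)=O\left(\frac{c\,k\log r}E\right).$$
If $c$ is small enough, then $\mathcal N<r^{k/(4E)}$.

\medskip
{\bf Step 4: The coloring.} Give each value of $\Phi$ an independent, uniformly random color from $[r]$, and give $d\in\R$ the color of $\Phi(d)$. By \eqref{eq:kappa}, each of the $\mathcal N$ sequences is monochromatic with probability $r^{1-\kappa}\le r^{-k/(4E)}$. So for some choice of colors none of them is monochromatic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Take $S=[k]$, $M=k$ and $g=1$, and let $K$ be as in Theorem~\ref{thm:master}. If $K<145$, the asserted lower bound on $\log_2w(k;r)$ is less than $1$, and there is nothing to prove. Otherwise Theorem~\ref{thm:master} gives an $r$-coloring of the integers with no monochromatic $k$-AP of common difference at most $N=2^{(K/145^s)^s}$. Hence $w(k;r)>N$.
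\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:uniform} with $s=\lfloor\log k/(2\log145)\rfloor$, so that $145^s\le\sqrt k$. As $k\to\infty$, uniformly in $r$, we get
$$\log_2w(k;r)\ge(k\log_2r)^{(1/2-o(1))s}=(k\log_2r)^{(1-o(1))(\log k)/(4\log145)}.$$
The theorem follows since $4\log145<19.91$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:euclid}]
Apply Theorem~\ref{thm:master} with $r=2$, $g=2$, $S=[k]$, $M=k$ and the same $s$ as in the previous proof. Then $K=k^{1-o(1)}$, and $(K/145^s)^s\ge2k^{(\log k)/20}$ for large $k$. Give each point of $\R^n$ the color of its squared Euclidean norm. Along a progression $a+tv$, the squared norm is a quadratic polynomial in $t$. Its leading coefficient is the squared length of $v$, which lies in the permitted range.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:patterns}]
Apply Theorem~\ref{thm:master} with $r=2$ and $s=\lfloor\varepsilon\log k/(2\log145)\rfloor$. We have $g\le k^{1/4}$ and $2^s\le k^{1/2}$, so $g2^s\le k$. Also $K\ge(c\log2)k^\varepsilon$ and $145^s\le k^{\varepsilon/2}$. Hence $(K/145^s)^s\ge k^{\varepsilon^2(\log k)/20}$ when $k$ is large.
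\end{proof}

\section{Concluding remarks}

The constant $145$ can be replaced by any number larger than $144=9\cdot4\cdot2\cdot2$. The factor $9$ comes from the lengths and degrees of the programs and from skipping rounds, and the factor $4$ from the precision of the labels. One factor $2$ comes from the repetition of labels, and the other from the growth of the width. We have no reason to think that this constant, or the resulting $1/20$, is optimal.

We have not determined the order of $\log\log w(k;r)$, even for two colors. Theorem~\ref{thm:main} shows that it is $\Omega(\log k\cdot\log(k\log r))$, which is far below the upper bounds cited in the introduction. Our construction cannot improve this order. Each round doubles the degree, which has to stay below $k$, and each round gains a factor of at most $k\log r$. Rankin's construction is limited in the same way. It would be very interesting to know whether $\log w(k;r)\le(k\log r)^{O(\log k)}$.

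\end{document}
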